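\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent Proof. }
\newcommand{\epf}{\hfill$\#$\par\medskip}
\title{\textbf{Uniqueness and Nonuniqueness of Complete Ricci Flows with Unbounded Curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Chen and Zhu proved that a complete Ricci flow with bounded curvature is determined by its initial metric, and Lee extended this to curvature bounded by $C/t$. In higher dimensions it has remained open whether any curvature bound is needed. We show that one is needed, and we find the sharp exponents. For $n\ge6$ and $p,q\ge0$, smooth complete $n$-dimensional Ricci flows with $|Rm|\le Ct^{-p}(1+d_t)^q$ are determined by their initial metrics if and only if $p<2$ and $q\le2$. Here $d_t$ is the distance from a fixed point. The uniqueness part holds in every dimension.
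\end{abstract}

\section{Introduction}

Let $(M^n,g_0)$ be a connected complete Riemannian manifold. We study Hamilton's Ricci flow
\begin{equation}
\frac{\partial}{\partial t}g=-2Ric(g),\qquad g(0)=g_0 .
\end{equation}
By a \emph{complete solution} we mean one that is smooth on $M\times[0,T]$ and complete at every time. We write $d_t(x)$ for the distance at time $t$ from $x$ to a fixed point $o$.

On compact manifolds, existence and uniqueness are due to Hamilton \cite{Ha}, with a second proof by De Turck \cite{De}. For complete solutions with bounded curvature, existence is due to Shi \cite{Sh} and uniqueness to Chen and Zhu \cite{CZ}. Kotschwar \cite{K1} proved uniqueness when $|Rm|\le Ct^{-p}(1+d_0)^2$ with $p<\frac12$, provided the solutions are uniformly equivalent to $g_0$ and a volume growth condition holds. In \cite{K2} he treated $|Rm|\le Ct^{-p}$ with $p<1$. The scaling invariant bound $|Rm|\le C/t$ was reached by Lee and Ma \cite{LM} for uniformly equivalent solutions, and by Lee \cite{L} in general.

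One may hope that completeness alone implies uniqueness. This is true on surfaces, by Topping \cite{T2}. Chen \cite{C} proved it in dimension three for noncollapsed initial metrics with bounded nonnegative curvature. Recently Huang and Peng \cite{HP} proved it for a short time, in every dimension, when $g_0$ has a lower Ricci bound and a positive injectivity radius. The examples of nonuniqueness for complete flows that we know of either attain their initial data in a weakened sense \cite{T1} or start from a singular space \cite{AK}.

The scalar equation $\partial_tw=\Delta w+Kw$ suggests where the threshold lies. Its fronts travel at speed $2\sqrt K$. So uniqueness should hold as long as a signal of speed $\sqrt{|Rm|}$ cannot arrive from infinity in finite time. This allows much more than $C/t$, and our first theorem confirms it.

\begin{thm}\label{A}
Let $\lambda:(0,T]\to(0,\infty)$ be nonincreasing, with $\int_0^T\lambda\,dt<\infty$. Let $g(t)$ and $\tilde g(t)$ be complete solutions on $M^n\times[0,T]$ with the same initial metric. Suppose that each satisfies, with respect to its own distance function,
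\begin{equation}\label{hyp}
|Rm|(x,t)\le\lambda(t)^2\,(1+d_t(x))^2\qquad\text{on }M\times(0,T].
\end{equation}
Then $g(t)=\tilde g(t)$ for all $t\in[0,T]$.
\end{thm}

No equivalence of metrics, volume bound or injectivity radius bound is assumed. Our second theorem shows that uniqueness fails immediately beyond this range.

\begin{thm}\label{B}
Let $n\ge6$ and $\gamma\ge1$. For some $T>0$ there are pairwise distinct complete solutions $G_\eta(t)$, $\eta\in[0,1]$, on $(\R^{n-2}\times S^2)\times[0,T]$, all with the same initial metric, such that
$$|Ric|\le C/t,\qquad |Rm|\le Ct^{-2\gamma}.$$
If $\gamma>1$, they also satisfy $|Rm|\le C(1+d_t)^{2\gamma/(\gamma-1)}$. Moreover, the initial metric has an isometry which, for each $\eta>0$, fails to preserve $G_\eta(t)$ for all small $t>0$.
\end{thm}

To prove Theorem \ref{A} we compare the two solutions directly, as Kotschwar does in \cite{K1}, through a parabolic equation coupled to an ordinary differential equation. We work at the curvature scale, and show that the difference decays exponentially inside a ball whose boundary recedes at speed $C\sqrt{|Rm|}$.

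For Theorem \ref{B} we use warped products over a surface. The fiber is the Euclidean Schwarzschild metric, which is Ricci flat and linearly unstable (Gross, Perry and Yaffe \cite{GPY}; see Gregory and Laflamme \cite{GL} for the resulting instability of products). A small fiber is very unstable. We give the warping function a sequence of wells, which become deeper and shorter lived as they go to infinity. Each well amplifies a perturbation, passes it inwards, and then fills up. Nonuniqueness for scalar equations with large potentials is studied in \cite{EP}, and the passage from linear instability to nonuniqueness is familiar in fluid dynamics, see \cite{ABC}.

Together the two theorems settle the whole range of power bounds, both for uniqueness and for the preservation of isometries proved in \cite{CZ}.

\begin{cor}\label{Cor}
Let $n\ge6$ and $p,q\ge0$. Consider the $n$-dimensional complete solutions that satisfy $|Rm|\le Ct^{-p}(1+d_t)^q$ for some $C$. The following are equivalent.
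\begin{itemize}
\item[(i)] Two such solutions with the same initial metric coincide.
\item[(ii)] Every such solution keeps all isometries of its initial metric.
\item[(iii)] $p<2$ and $q\le2$.
\end{itemize}
\end{cor}

The initial metrics in Theorem \ref{B} have unbounded curvature. We do not decide whether completeness alone implies uniqueness in dimensions $3$, $4$ and $5$.

Section 2 contains the proof of Theorem \ref{A}. In Section 3 we correct approximate solutions to exact ones. This is used in Section 4 to build the warped product, and again in Section 5 to prove Theorem \ref{B}. Throughout, $\alpha=\frac12$, and $C,c$ are positive constants that may change from line to line. The Lichnerowicz Laplacian is
$$\Delta_Lh_{ij}=\Delta h_{ij}+2R_{ikjl}h_{kl}-R_{ik}h_{kj}-R_{jk}h_{ki}.$$

\section{The uniqueness of the Ricci flow with unbounded curvature}

We use two standard estimates.
\begin{itemize}
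\item Shi \cite{Sh}: if $|Rm|\le Ar^{-2}$ on $B_{g(t)}(x,r)\times[t-r^2/2,t]$, then $|\nabla^iRm|(x,t)\le C(n,A,i)r^{-2-i}$.
\item Perelman \cite[Lemma 8.3(b)]{P}: if $|Rm|\le Ar^{-2}$ at time $t$ on the balls of radius $r$ about $o$ and $x$, then $\partial_td_t(x)\ge-C(n,A)/r$.
\end{itemize}
Where $|\nabla^iRm|\le C_ir^{-2-i}$, the exponential map pulls the metric back to a metric with controlled coefficients on a Euclidean ball of radius $cr$. We always apply Schauder estimates in these charts, so no injectivity radius bound is needed.

\subsection{A local estimate for the difference of two solutions}

For a tensor $h$ and $r>0$, put
$$|h|_{2+\alpha,r}(x)=\sum_{i=0}^2r^i|\nabla^ih|(x)+r^{2+\alpha}\sup_{0<|v|\le r}\frac{|\nabla^2h(\exp_xv)-\Pi_v\nabla^2h(x)|}{|v|^\alpha},$$
where $\Pi_v$ is parallel transport and the metric is $g(t)$. For two complete solutions $g,\tilde g$, set
$$h=\tilde g-g,\qquad S=Ric(\tilde g)-Ric(g),\qquad D_r=|h|_{2+\alpha,r}+r^2|S|_{2+\alpha,r}.$$
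The quantity $D_r$ is invariant under parabolic rescaling.

\begin{lem}\label{step}
For every $A$ there is $L=L(n,A)$ with the following property. Let $B=\{d_0<\rho\}$ and $\tau\le1$. Suppose that both solutions satisfy $|\nabla^iRm|\le A$ on $B\times[0,\tau]$ for $i\le8$, and that $D_1(\cdot,0)\le\frac12e^{d_0-\rho}$ on $B$. Then
$$D_1(x,t)\le Le^{d_0(x)-\rho}\qquad\text{for }d_0(x)\le\rho-L,\quad 0\le t\le\tau .$$
\end{lem}

\pf In the exponential charts of $g(0)$, the metrics $g(t)$ are uniformly positive and bounded in $C^6$. After enlarging $L$, we may therefore compute $D=D_1$ with respect to $g(0)$.

We first bound $D$ crudely. The metrics $\tilde g(t)$ are uniformly equivalent to $g(0)$ on $B$, and the Christoffel symbols $\tilde\Gamma(0)$ are bounded in $C^{1+\alpha}$. The tensor $Y=\partial_t\tilde\Gamma=\tilde g^{-1}*\tilde\nabla\widetilde{Ric}$ is bounded, as are $\tilde\nabla Y$ and $\tilde\nabla^2Y$. Using $\partial=\tilde\nabla+\tilde\Gamma*$ and integrating in time, we bound in turn $\tilde\Gamma$, $\partial Y$, $\partial\tilde\Gamma$ and $\partial^2Y$. Hence $\tilde\Gamma(t)$ is bounded in $C^{1+\alpha}$. The identities
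$$\partial\tilde g=\tilde\Gamma*\tilde g,\qquad \partial\widetilde{Ric}=\tilde\nabla\widetilde{Ric}+\tilde\Gamma*\widetilde{Ric}$$
then bound $\tilde g$ and $\widetilde{Ric}$ in $C^{2+\alpha}$. Thus
\begin{equation}\label{crude}
D\le C\qquad\text{on }\{d_0\le\rho-3\}\times[0,\tau].
\end{equation}

Since $\partial_tRic=\Delta_LRic$ along a Ricci flow,
$$\partial_th=-2S,\qquad \partial_tS=\tilde\Delta_LS+F,\qquad F=(\tilde\Delta_L-\Delta_L)Ric(g)=\sum_{i\le2}a_i*\partial^ih .$$
The $a_i$ and the coefficients of $\tilde\Delta_L$ are smooth functions of the $2$-jets of $g$, $\tilde g$ and $Ric(g)$. By the preceding paragraph they are uniformly $C^\alpha$ in space and Lipschitz in time. Let $I=[t_0,t_0+\delta]\cap[0,\tau]$ with $\delta\le1$. Integrating the two equations in time, we find in each chart
$$\|F\|_{C^{\alpha,\alpha/2}(I)}+\sup_I|S|\le C\sup D(\cdot,t_0)+C\delta^{1/2}\sup_ID .$$
The Schauder estimate for $S$, interior in space and up to the time $t_0$, now gives
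$$\sup_ID(x,\cdot)\le C\sup_{B(x,2)}D(\cdot,t_0)+C\delta^{1/2}\sup_{B(x,2)\times I}D\qquad\text{if }d_0(x)\le\rho-6,$$
with $C$ independent of $\delta$. Let $m(t)$ be the supremum of $e^{\rho-d_0}D$ over $\{d_0\le\rho-3\}\times[0,\min(t,\tau)]$. Using \eqref{crude} where $d_0\ge\rho-6$, we obtain
$$m(t_0+\delta)\le C+Cm(t_0)+C\delta^{1/2}m(t_0+\delta).$$
Fix $\delta=\delta(n,A)$ so that the last term can be absorbed. A bounded number of iterations gives $m(\tau)\le C$.
\epf

\subsection{Proof of Theorem \ref{A}}

It suffices to prove $g=\tilde g$ on $[0,T_0]$, for some $T_0\in(0,1]$ depending only on $n$ and $\lambda$. Indeed, $\lambda$ is nonincreasing, so \eqref{hyp} persists when the initial time is moved forward.

Replace $\lambda(t)$ by the larger function
$$t^{-1/2}+2\int_0^1\sigma\lambda(\sigma t)\,d\sigma=t^{-1/2}+2t^{-2}\int_0^ts\lambda(s)\,ds .$$
This is nonincreasing and integrable, and its product with $t^2$ is nondecreasing. So we may assume
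\begin{equation}\label{lam}
\lambda(t)\ge t^{-1/2},\qquad\lambda(t/2)\le4\lambda(t).
\end{equation}
In the rest of the proof, constants depend only on $n$.

Perelman's estimate with $r=[\lambda(t)(1+d_t(x))]^{-1}$ gives $\partial_td_t\ge-C\lambda(1+d_t)$. For small $T_0$, therefore,
\begin{equation}\label{dist}
1+d_s\le2(1+d_t)\qquad\text{for }0\le s\le t\le T_0 .
\end{equation}
By \eqref{lam}, \eqref{dist} and Shi's estimates with the same $r$, we have $|\nabla^iRm|\le C_i[\lambda(1+d_t)]^{2+i}$. The same statements hold for $\tilde g$ and its distance $\tilde d_t$.

Fix $R\ge1$. By \eqref{dist}, the sets $\{d_t\le8R\}$ and $\{\tilde d_t\le8R\}$, $t\le T_0$, lie in one compact set, on which both solutions are smooth up to $t=0$. Choose $t_*>0$ small, depending on $R$ and on the solutions, and put $r(t)=[R\lambda(\max(t,t_*))]^{-1}\le1$. Then, with $A=A(n)$,
\begin{equation}\label{cap}
|\nabla^iRm|\le Ar(t)^{-2-i}\qquad\text{on }\{d_t\le8R\},\quad 0\le t\le T_0,\quad i\le8,
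\end{equation}
and likewise for $\tilde g$.

Let $\epsilon$ be a small and $N$ a large dimensional constant. Starting from $t_0=0$ and $\rho_0=2R$, define
$$r_j=r(t_j),\qquad t_{j+1}=\min(t_j+\epsilon r_j^2,\,T_0),\qquad\rho_{j+1}=\rho_j-Nr_j .$$
The times $t_j$ reach $T_0$ after finitely many steps. Since $r_j^2\le\max(t_j,t_*)$, \eqref{lam} gives $r_j\le r_{j+1}\le4r_j$. For $t_j<T_0$ it follows that
$$\sum_{i<j}r_i\le\frac4\epsilon\int_0^{T_0}\frac{dt}{r(t)}\le\frac{4R}\epsilon\int_0^{T_0}\lambda\,dt .$$
So we can choose $T_0$, independently of $R$, such that $\rho_j\ge R$ whenever $t_j<T_0$. We claim that, for these $j$,
\begin{equation}\label{ind}
D_{r_j}(\cdot,t_j)\le\tfrac12e^{(d_{t_j}-\rho_j)/r_j}\qquad\text{on }B_j=\{d_{t_j}<\rho_j\}.
\end{equation}

For $j=0$ the left side vanishes. Assume \eqref{ind} for $j$. Each point of $B_j$ is joined to $o$ inside $B_j$ by a curve of length at most $3R$ in both metrics at time $t_j$. If $\epsilon$ is small, then \eqref{cap} and continuity show that these lengths stay below $5R$ until $t_{j+1}$. Hence \eqref{cap} holds for both solutions on $B_j\times[t_j,t_{j+1}]$. Lemma \ref{step}, rescaled, gives
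\begin{equation}\label{out}
D_{r_j}(\cdot,t)\le Le^{(d_{t_j}-\rho_j)/r_j}\qquad\text{on }\{d_{t_j}\le\rho_j-Lr_j\},\quad t_j\le t\le t_{j+1}.
\end{equation}
On $B_{j+1}$ we have $d_t\le5R$ for $t\le t_{j+1}$, by \eqref{dist}. So \eqref{cap} and Perelman's estimate give $d_{t_j}\le d_{t_{j+1}}+Cr_j$ there. Since $r_{j+1}\le4r_j$, \eqref{out} yields, for large $N$,
$$D_{r_{j+1}}(\cdot,t_{j+1})\le Ce^{-N}e^{(d_{t_{j+1}}-\rho_{j+1})/r_j}\qquad\text{on }B_{j+1}.$$
The last exponent is negative and $r_j\le r_{j+1}$. So \eqref{ind} holds for $j+1$ once $Ce^{-N}\le\frac12$.

Now fix $x\in M$ and $t\le T_0$. For large $R$, \eqref{out} and \eqref{dist} give $|h|(x,t)\le Le^{2d_t(x)+1-R}$. Letting $R\to\infty$ proves the theorem.
\epf

\section{Ricci-De Turck flow near an approximate solution}

Let $\bar g(t)$ be a smooth family of complete metrics on $M\times[0,T]$, $T\le1$. Assume that for some $\nu\ge\frac12$ and all $i\ge0$,
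\begin{equation}\label{bg}
|\partial_t\bar g|\le C/t,\qquad|\nabla^iRm|+|\nabla^i\partial_t\bar g|\le C_it^{-\nu(2+i)} .
\end{equation}
Norms and operators in this section refer to $\bar g$. Put $\mathcal E=-\partial_t\bar g-2Ric(\bar g)$. Let $P(t,s)$, $0<s\le t$, be the solution operator of $\partial_th=\Delta_Lh$ on bounded symmetric $2$-tensors, and let $\|P(t,s)\|$ be its norm on $L^\infty$. We write $\|\cdot\|_\alpha(t)$ and $\|\cdot\|_{2+\alpha}(t)$ for the parabolic H\"older norms on $M\times[t-t^{2\nu}/2,t]$ in which derivatives and H\"older quotients are measured with $t^\nu$ as the unit of length.

\begin{prop}\label{pert}
There is $N_0$, depending only on $\bar g$ and $\nu$, with the following property. Let $b$ be a positive increasing continuous function on $(0,T]$ with $b(t)\le Ct^{N_0}$. Let $h_0$ be a trace free and divergence free solution of $\partial_th_0=\Delta_Lh_0$ on $M\times(0,T]$. Suppose that
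\begin{equation}\label{pa}
\|h_0\|_{2+\alpha}\le Cb,\qquad\|\mathcal E\|_\alpha\le Cb^{3/2},\qquad\int_0^t\|P(t,s)\|\,b(s)^{3/2}ds\le Cb(t)^{5/4}.
\end{equation}
Then there is a complete solution $g(t)$ on some interval $[0,T']$ with $g(0)=\bar g(0)$ and
\begin{equation}\label{pc}
|g-\bar g-h_0|\le b^{6/5}.
\end{equation}
The time $T'>0$ depends only on $\bar g,\nu,b$ and $C$. There are diffeomorphisms $\phi_t$, moving points by $\bar g(t)$-distance at most $1$, such that
\begin{equation}\label{pr}
|Rm(g)|_g\le2|Rm(\bar g)|\circ\phi_t+1,\qquad|Ric(g)|_g\le2|Ric(\bar g)|\circ\phi_t+1 .
\end{equation}
If $h_0=0$, every common isometry of the metrics $\bar g(t)$ preserves $g(t)$.
\end{prop}

\pf For $\hat g=\bar g+h$, let $W^k=\hat g^{ij}(\hat\Gamma^k_{ij}-\bar\Gamma^k_{ij})$. The Ricci-De Turck flow $\partial_t\hat g=-2Ric(\hat g)+\mathcal L_W\hat g$ takes the form (see \cite{De,Sh})
$$\partial_th=\Delta_Lh+\mathcal E+Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+Rm*h*h,$$
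where the coefficients of the contractions are smooth functions of $h$. For tensors with $\|\cdot\|_{2+\alpha}\le\frac12$,
$$\|Q(h)-Q(h')\|_\alpha\le Ct^{-2\nu}\big(\|h\|_{2+\alpha}+\|h'\|_{2+\alpha}\big)\|h-h'\|_{2+\alpha}.$$

We look for $h=h_0+k$, where $k$ is a fixed point of
$$k\longmapsto\int_0^tP(t,s)\,[\mathcal E+Q(h_0+k)](s)\,ds$$
in the unit ball of the norm $\sup_{0<t\le T'}\|k\|_{2+\alpha}/b$. If $\|F\|_\alpha\le b^{3/2}$, then $\int_0^tP(t,s)F(s)\,ds$ is bounded by $Cb^{5/4}$, by \eqref{pa}. Since $b$ is increasing, the interior Schauder estimate gives the same bound for its norm $\|\cdot\|_{2+\alpha}$. Also $t^{-2\nu}b^2\le Cb^{3/2}$ if $N_0\ge4\nu$. So both the size and the Lipschitz constant of our map on the unit ball are at most $Cb(T')^{1/4}$. For small $T'$ it has a unique fixed point there, and $\|k\|_{2+\alpha}\le Cb^{5/4}$.

If $N_0$ is large, then on compact sets $\hat g$ extends to $t=0$ in $C^{2+\alpha,1+\alpha/2}$, with $\hat g(0)=\bar g(0)$. In coordinates it solves $\partial_t\hat g=\hat g^{ij}\partial_i\partial_j\hat g+f(x,t,\hat g,\partial\hat g)$, where $f$ and the initial data are smooth. By Schauder theory $\hat g$ is smooth on $M\times[0,T']$.

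The part of $W$ that is linear in $h$ is $\operatorname{div}h-\frac12\nabla\operatorname{tr}h$, and it vanishes on $h_0$. Hence $|W|+|\nabla W|\le Ct^{-2\nu}b^{5/4}$. By \eqref{bg}, for $s\le t$ the ratio of the metrics $\bar g(s)$, $\bar g(t)$ and the difference of their connections are bounded by a constant times a fixed power of $1/s$. So, for some $N_1$ depending only on $\bar g$ and $\nu$,
\begin{equation}\label{W}
|W(s)|_{\hat g(t)}+|\mathcal L_{W(s)}\hat g(t)|_{\hat g(t)}\le Cs^{-N_1}b(s)^{5/4}\le Cb(s)^{6/5},
\end{equation}
provided $N_0\ge20N_1$. In particular $W$ is bounded in the complete metric $\hat g(T')$. Thus $-W$ generates diffeomorphisms $\phi_t$ with $\phi_0=\mathrm{id}$, and $g(t)=\phi_t^*\hat g(t)$ is a smooth Ricci flow.

For fixed $t$, integrate $\partial_s\phi_s^*\hat g(t)=-\phi_s^*\mathcal L_{W(s)}\hat g(t)$ over $[0,t]$. By \eqref{W}, both $|g(t)-\hat g(t)|$ and the displacement of $\phi_t$ are at most $Ctb(t)^{6/5}$. For small $T'$ this gives \eqref{pc} and completeness. Since $|Rm(\hat g)-Rm(\bar g)|\le Ct^{-2\nu}b$, we also get \eqref{pr}. The last assertion follows from the uniqueness of the fixed point.
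\epf

\section{A warped product flow with infinitely many wells}

Let $\Sigma=\R^2$, and let $\iota(x^1,x^2)=(-x^1,x^2)$. If $(E^4,g_E)$ is Ricci flat, then $g_\Sigma(t)+e^{2u(t)}g_E$ is a Ricci flow exactly when
\begin{equation}\label{warp}
\partial_tg_\Sigma=-2Ric(g_\Sigma)+8(\nabla^2u+du\otimes du),\qquad\partial_tu=\Delta u+4|\nabla u|^2 .
\end{equation}
These equations do not depend on $E$, so in this section we take $E=\R^4$. Fix $\gamma\ge1$ and put $\theta=1/(1000\gamma)$. Our aim is the following theorem.

\begin{thm}\label{back}
For some $T\in(0,\frac14]$ there is an $\iota$-invariant complete solution $g_\Sigma+e^{2u}g_{\R^4}$ on $[0,T]$ with these properties.
\begin{itemize}
\item[(a)] $|Rm|+|\nabla u|^2\le C/t$ and $\operatorname{inj}(g_\Sigma(t))\ge c\sqrt t$.
\item[(b)] $e^{-2u}\le1.01\,t^{-2\gamma}$. If $\gamma>1$, then also
$$|Rm|+e^{-2u}\le C\big(1+d_{g_\Sigma(t)}(0,x)\big)^{2\gamma/(\gamma-1)}.$$
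\item[(c)] Let $\Omega_t=\{x:x^1>0,\ e^{-2u(x,t)}\ge\frac12t^{-2\gamma}\}$. For each $t_0>0$ the set $\bigcup_{t\ge t_0}\Omega_t$ is bounded. With respect to $g_\Sigma(t)$, any two points of $\Omega_t$ are joined by a path of length at most $Ct^{1-\gamma}$ whose $1$-neighborhood lies in $\{x^1>1\}$.
\item[(d)] For each $t\le T/2$ there is $x'\in\Omega_t$ such that $e^{-2u(\cdot,s)}\ge0.97\,s^{-2\gamma}$ on $B_{g_\Sigma(t)}(x',c\sqrt t)$ for all $s\in[t,(1+\theta)t]$.
\end{itemize}
\end{thm}

Each well is cut out of an expanding soliton. For the gluing of expanders in another setting, see Gianniotis and Schulze \cite{GS}.

\subsection{An expanding soliton}

\begin{lem}\label{sol}
For every $\kappa>0$ there is a Ricci flow $g^*+e^{2u^*}g_{\R^4}$ on $\R^2\times\R^4$, $t>0$, with $g^*$ and $u^*$ rotationally symmetric, such that:
\begin{itemize}
\item[(i)] $|\nabla^iRm|\le C_it^{-1-i/2}$, and $g^*(t)$-balls of radius $\rho\le\sqrt t$ have area at least $c\rho^2$;
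\item[(ii)] $u^*(x,t)\ge\kappa\log t$, with equality at $x=0$;
\item[(iii)] $g^*$ and $u^*$ extend smoothly to $t=0$ on $\{|x|>\frac12\}$, with $g^*(0)$ positive definite, and the $g^*(t)$-radius of $\{|x|\le3\}$ is bounded for $t\le2$.
\end{itemize}
\end{lem}

\pf We solve $Ric(\mathcal G)+\frac12\mathcal G=\frac12\mathcal L_X\mathcal G$ for
$$\mathcal G=ds^2+a(s)^2d\vartheta^2+e^{2v(s)}|dy|^2,\qquad X=\xi(s)\partial_s-(\kappa-\tfrac12)\,y\cdot\partial_y .$$
Put $Y=(a'/a,\,2v')$, $Z=\xi+a'/a+4v'$ and $\mathbf m=(\frac12,2\kappa)$. The equations are
\begin{equation}\label{ode}
Y'=\mathbf m-ZY,\qquad Z'=\tfrac12-|Y|^2 .
\end{equation}
In terms of $z=Z-a'/a$, they are the case $\mu=1$ of
$$a''=\tfrac\mu2a-za',\qquad(z/a)'=-4v'^2/a,\qquad(av')'=a(\mu\kappa-zv').$$
Consider the integrated system, with $a(0)=v(0)=0$:
$$a'=1+\int_0^s(\tfrac\mu2a-za'),\qquad\frac za=1-4\int_0^s\frac{v'^2}a,\qquad\frac{v'}s=\frac1{sa}\int_0^sa(\mu\kappa-zv').$$
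Regard $(a',z/a,v'/s)$ as a triple of even holomorphic functions on $\{|s|<s_0\}$, real on the real axis and within $\frac12$ of $(1,1,0)$. For small $s_0$ and $\mu\ge0$, the right sides map this set to itself with Lipschitz constant $O(s_0^2+\mu)$. So there is a solution, continuous in $\mu$. By parity, $\mathcal G$ and $X$ are smooth at $s=0$.

For $\mu=0$ we have $v'=0$ and $z=a$. Hence $z-2|v'|\ge c$ at $s_0/2$ for small $\mu>0$. The functions $\sqrt\mu\,a(s/\sqrt\mu)$, $z(s/\sqrt\mu)/\sqrt\mu$ and $v(s/\sqrt\mu)$ solve the differential equations with $\mu=1$. Taking $\mu$ small, we get a solution of \eqref{ode} which satisfies, at some point,
$$Z-|Y|\ge z-2|v'|>2|\mathbf m| .$$

As long as $Z-|Y|>2|\mathbf m|$ and $|Y|\ge\frac12$, we have $|Y|'\le|\mathbf m|-Z|Y|\le-|Y|^2$, and so $(Z-|Y|)'\ge\frac12$. The solution therefore enters the region $\{|Y|<\frac12,\ Z>2|\mathbf m|\}$. This region is invariant, and in it $\frac14\le Z'\le\frac12$. Thus the solution exists for all $s$. Both components of $Y$ are positive near $s=0$, and by \eqref{ode} they stay positive. So $a$ and $v$ are increasing.

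From \eqref{ode} we get $Y=O(1/s)$, then $Z=s/2+O(1)$, and then $\xi=s/2+O(1)$. If $Y^{(l)}=O(s^{-1-l})$ for $l<i$, then differentiating gives $(Y^{(i)})'=-ZY^{(i)}+O(s^{-i})$, whence $Y^{(i)}=O(s^{-1-i})$. In the natural orthonormal frame the connection coefficients of $\mathcal G$ are constant multiples of the components of $Y$. Consequently
\begin{equation}\label{dec}
|\nabla^iRm(\mathcal G)|\le C_i(1+s)^{-2-i}.
\end{equation}

Let $\Psi_t$ be generated by $-X/t$, with $\Psi_1=\mathrm{id}$. It has the form $\Psi_t(x,y)=(\psi_t(x),t^{\kappa-1/2}y)$. Then $t\Psi_t^*\mathcal G$ is a Ricci flow, with $u^*=\kappa\log t+v\circ\psi_t$. This gives (ii). Part (i) follows from \eqref{dec} and the monotonicity of $a$.

Since $\xi-s/2$ is bounded, $\partial_t[\sqrt t\,s(\psi_tx)]=O(t^{-1/2})$. Hence
$$d_{g^*(t)}(0,x)=\sqrt t\,s(\psi_tx)=s(x)+O(1)\qquad\text{for }0<t\le2 .$$
By \eqref{dec}, outside a fixed disc the curvature of the flow and all its derivatives remain bounded as $t\to0$. So the flow extends smoothly to $t=0$ there. Dilating the coordinate $x$ gives (iii).
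\epf

\subsection{Proof of Theorem \ref{back}}

Let $\sigma'=-\sigma^\gamma$ with $\sigma(0)=1$, and put $\tau_j=\sigma(\theta j)$ for $j\ge1$. Then $\tau_j\to0$ and $0<\log(\tau_j/\tau_{j+1})\le\theta$. Let $D_j(\rho)$ be the Euclidean disc of radius $\rho$ about $x_j=(10j,0)$. We describe the construction on $\{x^1\ge0\}$ and extend it by $\iota$.

Apply Lemma \ref{sol} with $\kappa=2\gamma$. The $j$-th model solution of \eqref{warp} is
$$g_j=g^*(x-x_j,t+\tau_j),\qquad u_j=u^*(x-x_j,t+\tau_j)+\beta_j,\qquad\beta_j=-\gamma\log(4\tau_j).$$
It satisfies
\begin{equation}\label{well}
e^{u_j}\ge\Big(\frac{(t+\tau_j)^2}{4\tau_j}\Big)^{\gamma}=t^\gamma\cosh^{2\gamma}\Big(\frac12\log\frac t{\tau_j}\Big),\qquad\text{with equality at }x_j .
\end{equation}
The $\beta_j$ are bounded below and have bounded increments. So there is a smooth function $\beta\ge-C$, constant near $\{x^1=0\}$ and equal to $\beta_j$ on $D_j(3)$, whose derivatives of positive order are all bounded. With a fixed cutoff function, define initial data equal to $(g_j,u_j)|_{t=0}$ on $D_j(2)$ and to $(g_{\R^2},\beta)$ outside the discs $D_j(3)$.

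Let $\Sigma'$ be the complement of the discs $D_j(1)$. By Lemma \ref{sol}(iii), on $\Sigma'$ the initial metric is uniformly equivalent to $g_{\R^2}$, and both it and $du$ are bounded in every $C^k$. Equation \eqref{warp} determines a formal Taylor series in $t$, whose coefficients of positive order are bounded in every $C^k(\Sigma')$. Sum this series by Borel's lemma, with uniform bounds. On $D_j(2)\setminus D_j(1)$ the sum agrees with $(g_j,u_j)$ to infinite order at $t=0$, uniformly in $j$, and we interpolate between the two there.

For small $T$ we obtain a smooth family of complete metrics $\bar g=\bar g_\Sigma+e^{2\bar u}g_{\R^4}$, equal to the $j$-th model over $D_j(1)$. It satisfies \eqref{bg} with $\nu=\frac12$, and $\|\mathcal E\|_\alpha=O(t^N)$ for every $N$. The maximum principle gives $\|P(t,s)\|\le(t/s)^C$. Thus Proposition \ref{pert} applies with $h_0=0$ and $b=t^N$, $N$ large. The resulting solution is invariant under $\iota$ and under all isometries of $\R^4$, so it has the form $g_\Sigma+e^{2u}g_{\R^4}$. After decreasing $T$,
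\begin{equation}\label{close}
\tfrac12\bar g_\Sigma\le g_\Sigma\le2\bar g_\Sigma,\qquad|u-\bar u|\le10^{-3}.
\end{equation}

We now check the four properties.

(a) By \eqref{pr}, $|Rm|\le C/t$. Both $-|\nabla u|^2$ and the curvature of $g_\Sigma$ are sectional curvatures of the warped product. Lemma \ref{sol}(i), \eqref{close} and the injectivity radius estimate of \cite{CGT} give $\operatorname{inj}\ge c\sqrt t$.

(b) The first bound follows from \eqref{well} and \eqref{close}, since $\bar u\ge-C$ on $\Sigma'$. For the second, $|Rm(\bar g)|+e^{-2\bar u}$ is bounded over $\Sigma'$ and is at most $C\tau_j^{-2\gamma}$ over $D_j(1)$. For $\gamma>1$ we have $\tau_j^{-1}\le Cj^{1/(\gamma-1)}$. The distance from $0$ to $D_j(1)$ is at least $cj$, because a path must cross the strips between the discs. Now use \eqref{pr} and \eqref{close}.

(c) By \eqref{well}, for small $T$ the set $\Omega_t$ lies in the discs $D_j(1)$ with $|\log(\tau_j/t)|\le2$. These indices are consecutive, and their number is at most
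$$1+\theta^{-1}\int_{t/e^2}^{e^2t}\sigma^{-\gamma}d\sigma\le Ct^{1-\gamma}.$$
Each disc has bounded diameter by Lemma \ref{sol}(iii). So we may join the two points to the centers of their discs, and join the centers along the $x^1$-axis.

(d) Take $x'=x_j$ with $|\log(\tau_j/t)|\le\theta$. By \eqref{well} and \eqref{close}, $e^{-2u(x',s)}\ge0.99\,s^{-2\gamma}$ for $s\in[t,(1+\theta)t]$. The gradient bound in (a) finishes the proof.
\epf

\section{The nonuniqueness of the Ricci flow}

\subsection{The unstable fiber}

From now on $E=\R^2\times S^2$ carries a constant multiple of the Euclidean Schwarzschild metric
$$(1-1/r)\,d\vartheta^2+(1-1/r)^{-1}dr^2+r^2g_{S^2},\qquad r\ge1,\quad\vartheta\in\R/4\pi\mathbb Z .$$
This metric is complete and Ricci flat. It has bounded geometry, and its curvature tends to zero at infinity. For a symmetric $2$-tensor $k$ on any manifold, put
$$\mathcal Q(k)=\int\big(-|\nabla k|^2+2R_{iajb}k_{ij}k_{ab}\big).$$
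The next lemma goes back to \cite{GPY}. We include a proof.

\begin{lem}\label{fiber}
The number $\Lambda=\sup\mathcal Q(k)/\|k\|_{L^2(E)}^2$ is positive. There is a bounded, trace free, divergence free tensor $\chi\ne0$ on $E$ with $\Delta_L\chi=\Lambda\chi$.
\end{lem}

\pf Write the displayed metric as $g_1+g_2$, where $g_2=r^2g_{S^2}$. The two factors have sectional curvature $r^{-3}$, and the mixed planes have curvature $-\frac12r^{-3}$. Also $|\nabla g_2|^2=4(1-1/r)r^{-2}$. For $k=r^{-3}(g_1-g_2)$ we find that $\mathcal Q(k)$ is a positive multiple of
$$\int_1^\infty\Big(16r^{-9}-52(1-1/r)r^{-8}\Big)r^2dr=\frac{14}{15}.$$
So $\Lambda>0$. The curvature decays, so the essential spectrum of $\Delta_L$ lies in $(-\infty,0]$. Hence $\Lambda$ is an eigenvalue, with an eigentensor $\chi\in H^1$, which is bounded by elliptic estimates. On a Ricci flat manifold $\operatorname{tr}\Delta_L=\Delta\operatorname{tr}$ and $\operatorname{div}\Delta_L=\Delta\operatorname{div}$. Thus $\operatorname{tr}\chi$ and $\operatorname{div}\chi$ are $L^2$ solutions of $\Delta f=\Lambda f$, and so they vanish.
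\epf

By scaling $g_E$ we can give $\Lambda$ any positive value. With $(g_\Sigma,u)$ from Theorem \ref{back}, put
$$G(t)=g_\Sigma(t)+e^{2u(t)}g_E,\qquad K(t)=\Lambda t^{-2\gamma},\qquad\Phi(t)=\int_t^TK(s)\,ds .$$
Then $G$ is a complete solution on $\Sigma\times E$, and $\Phi(t)\ge\Lambda(1/t-1/T)$. In an adapted orthonormal frame, the curvature of $G$ is the sum of the curvature of $g_\Sigma+e^{2u}g_{\R^4}$ and the intrinsic curvature of the fiber. The latter has size at most $C\Lambda e^{-2u}$ and has no Ricci part. So $G$ satisfies all the curvature bounds in Theorem \ref{B}. By Shi's estimates it satisfies \eqref{bg} with $\nu=\gamma$.

For a function $w(x,t)$ on $\Sigma$, consider $h_0=we^{2u}\chi$. Let
$$\mathcal A=\Delta_{g_\Sigma}+4\langle\nabla u,\nabla\,\cdot\,\rangle .$$
Since $\chi$ is trace free and divergence free, so is $h_0$ with respect to $G$. For the same reason, the warped product formulas reduce to
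\begin{align*}
\Delta h_0&=(\mathcal Aw)e^{2u}\chi+w\,\Delta_E\chi-2|\nabla u|^2h_0,\\
2Rm(h_0)&=2w\,Rm_E(\chi)+2|\nabla u|^2h_0 .
\end{align*}
The Ricci terms of $\Delta_Lh_0$ equal $2(\partial_tu)h_0$. Therefore $\partial_th_0=\Delta_Lh_0$ holds exactly when
\begin{equation}\label{lin}
\partial_tw=\mathcal Aw+\Lambda e^{-2u}w .
\end{equation}

\subsection{A linear solution coming from infinity}

\begin{lem}\label{wave}
If $\Lambda$ is large, then \eqref{lin} has a solution on $\Sigma\times(0,T]$ with $w\circ\iota=-w$ and
$$e^{-1.01\Phi(t)}\le\sup_\Sigma|w(\cdot,t)|\le e^{-0.9\Phi(t)}\qquad\text{for }0<t\le T/2 .$$
\end{lem}

\pf Fix a smooth odd nondecreasing function of $x^1$ that equals $1$ for $x^1\ge1$. For $t_0\in(0,T/2)$, let $w$ be the bounded solution on $[t_0,T]$ whose initial value is a positive multiple of this function. It is odd, and it is nonnegative on $\Sigma_+=\{x^1>0\}$. Choose the multiple so that $U=e^{0.9\Phi}w$ has supremum $1$. Constants in this proof are independent of $t_0$ and of $\Lambda\ge1$.

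We have $\partial_tU=\mathcal AU+(\Lambda e^{-2u}-0.9K)U$, and the last coefficient is negative on $\Sigma_+\setminus\Omega_t$. The initial supremum is attained on $\Omega_{t_0}$, which is nonempty by (d) of Theorem \ref{back}. The set $\{(x,t):x\in\Omega_t,\ t_0\le t\le T\}$ is compact by (c). So the maximum principle gives a point with $U(x_*,t_*)=1$ and $x_*\in\Omega_{t_*}$.

We claim that $t_*>T/2$. Suppose not, and put
$$H=t_*K(t_*)=\Lambda t_*^{1-2\gamma}\ge\Lambda,\qquad t_1=(1+\theta/100)t_*,\qquad t_2=(1+\theta)t_* .$$
By (a) and Shi's estimates, on $[t_*/2,2t_*]$ the metrics $g_\Sigma$ and the operator $\mathcal A$ are uniformly controlled at the scale $\sqrt{t_*}$. Since $|U|\le1$, the gradient estimate at the scale $K(t_*)^{-1/2}$ shows that $U(\cdot,t_*)\ge\frac12$ on a ball about $x_*$ of radius $cK(t_*)^{-1/2}$. This remains true if $t_*$ is close to $t_0$, because the initial value is constant near $x_*$.

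Let $B'$ be the ball about $x'\in\Omega_{t_*}$ given by (d). Consider the Dirichlet heat kernel of $\partial_t-\mathcal A$ on $\Sigma_+$, from time $t_*$ to time $t_1$. If two points are joined by a path of length $\ell$ whose $\sqrt{t_*}$-neighborhood lies in $\Sigma_+$, the kernel between them is at least $ct_*^{-1}e^{-C\ell^2/t_*}$. This follows from the local on-diagonal lower bound and $C(1+\ell^2/t_*)$ applications of the parabolic Harnack inequality. By (c), between our two balls we may take $\ell^2/t_*\le CH/\Lambda$. Since $w$ is a supersolution of $\partial_t-\mathcal A$ on $\Sigma_+$,
$$\inf_{B'}w(\cdot,t_1)\ge cH^{-1}e^{-CH/\Lambda}\,w(x_*,t_*).$$
By (d), $w\exp(-0.97\int_{t_1}^tK)$ is a nonnegative supersolution of $\partial_t-\mathcal A$ on $B'\times[t_1,t_2]$. So its value at $(x',t_2)$ is at least $c\inf_{B'}w(\cdot,t_1)$. On $[t_*,t_2]$ we have $0.99K(t_*)\le K\le K(t_*)$. Therefore
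\begin{align*}
U(x',t_2)&\ge cH^{-1}\exp\Big(-\frac{CH}\Lambda+0.97\int_{t_1}^{t_2}K-0.9\int_{t_*}^{t_2}K\Big)\\
&\ge cH^{-1}\exp\Big(\Big(\frac\theta{20}-\frac C\Lambda\Big)H\Big).
\end{align*}
For large $\Lambda$ this exceeds $1$, since $H\ge\Lambda$. This contradiction proves the claim.

Now let $t_0\to0$. The points $(x_*,t_*)$ stay in a compact set. By interior estimates a subsequence of the solutions converges to an odd solution with $|w|\le e^{-0.9\Phi}$, and equality holds at some point $(x_*,t_*)$ with $t_*\ge T/2$. For $t\le T/2$, the maximum principle and (b) give
$$e^{-0.9\Phi(t_*)}\le e^{1.01(\Phi(t)-\Phi(t_*))}\sup|w(\cdot,t)|,$$
which implies the lower bound.
\epf

We fix such a $\Lambda$, and from now on constants may depend on it.

\subsection{An estimate for the linearized flow}

We next show that no solution of the linearized equation grows much faster than the one just constructed.

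\begin{lem}\label{prop}
Along $G$ we have $\|P(t,s)\|\le Cs^{-3\gamma}e^{1.1(\Phi(s)-\Phi(t))}$ for $0<s\le t\le T$.
\end{lem}

\pf Let $k$ be a symmetric $2$-tensor of class $H^1$ on $\Sigma\times E$. Let $k^v$ be its restriction to the fibers, and let $\nabla^v$ and $Rm^v$ be their intrinsic connection and curvature. The fibers have second fundamental form $O(|\nabla u|)=O(t^{-1/2})$. So for $\delta\in(0,1)$,
$$|\nabla k|^2\ge(1-\delta)|\nabla^vk^v|^2-\frac{C_\delta}t|k|^2,\qquad Rm(k,k)\le Rm^v(k^v,k^v)+\frac Ct|k|^2 .$$
On each fiber, Lemma \ref{fiber} bounds the intrinsic form $\mathcal Q(k^v)$ by $\Lambda e^{-2u}\int|k^v|^2$. Moreover $\Lambda e^{-2u}\le1.01K$ and $|Rm^v|\le CK$. Fixing $\delta$ small and integrating over $\Sigma$, we obtain
\begin{equation}\label{form}
\mathcal Q(k)\le(1.02K+C/t)\int|k|^2 .
\end{equation}

Let $h(t)=P(t,s)h(s)$ with $|h(s)|\le1$, and suppose first that $t\le2s$. Since $|Ric|\le C/s$, the metrics on $[s,t]$ are uniformly equivalent. Fix a point $z$ and put $\psi=\exp(-C_1d_{G(s)}(z,\cdot)/\sqrt s)$. By volume comparison, $\int\psi^2\le C$ if $C_1$ is large. With $R$ the scalar curvature, \eqref{form} gives
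$$\frac d{dt}\int\psi^2|h|^2=2\mathcal Q(\psi h)+\int\big(2|\nabla\psi|^2-R\psi^2\big)|h|^2\le\Big(2.04K+\frac Cs\Big)\int\psi^2|h|^2 .$$
Hence $\|\psi h(t)\|_{L^2}\le Ce^{1.02(\Phi(s)-\Phi(t))}$.

By (a), (b) and the bounded geometry of $E$, balls of radius $s^\gamma$ have volume at least $cs^{6\gamma}$ and curvature at most $Cs^{-2\gamma}$. If $t-s\ge s^{2\gamma}$, the local mean value inequality yields
$$|h|(z,t)\le Cs^{-3\gamma}e^{1.02(\Phi(s)-\Phi(t))}.$$
If $t-s<s^{2\gamma}$, the same bound follows from the maximum principle.

For general $t$, divide $[s,t]$ at $2s,4s,\dots$. We have $\int_{s'}^{2s'}K\ge c/s'$. So for small $s'$ the factor $Cs'^{-3\gamma}$ from a full interval $[s',2s']$ is at most $\exp(0.08\int_{s'}^{2s'}K)$. The other full intervals contribute a bounded factor, and the last interval contributes at most $Cs^{-3\gamma}$.
\epf

\subsection{Proof of Theorem \ref{B}}

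By taking products with $\R^{n-6}$, we may assume $n=6$. Note that $\Sigma\times E=\R^4\times S^2$. Let $w$ be given by Lemma \ref{wave}, and put $h_0=we^{2u}\chi$, so that $|h_0|_G=|w|\,|\chi|_{g_E}$.

We apply Proposition \ref{pert} on $[0,T/2]$ with $\bar g=G$, $\nu=\gamma$, $b=e^{-0.9\Phi}$ and the linear solution $\eta h_0$, where $\eta\in[0,1]$. The function $b$ vanishes to infinite order at $t=0$, and $\mathcal E=0$. Lemma \ref{wave} and the interior Schauder estimate give $\|h_0\|_{2+\alpha}\le Cb$. By Lemma \ref{prop},
$$\int_0^t\|P(t,s)\|\,b(s)^{3/2}ds\le Ce^{-1.1\Phi(t)}\int_0^ts^{-3\gamma}e^{-0.25\Phi(s)}ds\le Ce^{-1.3\Phi(t)}\le Cb(t)^{5/4}.$$
So all the hypotheses hold, uniformly in $\eta$. We obtain complete solutions $G_\eta$ on a common time interval, with $G_\eta(0)=G(0)$ and
$$|G_\eta-G-\eta h_0|\le e^{-1.08\Phi}.$$
By \eqref{pr} they inherit the curvature bounds of $G$.

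On the other hand, $\sup|h_0(\cdot,t)|\ge ce^{-1.01\Phi(t)}$, and $\Phi(t)\to\infty$ as $t\to0$. So if $\eta\ne\eta'$, then $G_\eta(t)\ne G_{\eta'}(t)$ for all small $t>0$. Finally, $\iota$ preserves $G$ and reverses the sign of $h_0$. Hence
$$G_\eta-\iota^*G_\eta=2\eta h_0+O(e^{-1.08\Phi}).$$
For $\eta>0$ this is nonzero at all small positive times.
\epf

It remains to deduce Corollary \ref{Cor}. If (iii) holds, then Theorem \ref{A} with $\lambda=Ct^{-p/2}$ gives (i). The class of solutions does not depend on the choice of $o$, so it is invariant under diffeomorphisms. Pulling a solution back by an isometry of its initial metric then shows that (i) implies (ii). If $p\ge2$, Theorem \ref{B} with $\gamma=1$ contradicts (ii). If $q>2$, so does Theorem \ref{B} with $\gamma$ so large that $2\gamma/(\gamma-1)\le q$. Hence (ii) implies (iii).
\epf

\end{document}
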